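\documentclass[11pt,oneside]{amsart}
\usepackage{amssymb,enumitem,geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\setlist[enumerate]{label=\textup{(\alph*)},itemsep=2pt}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Exp}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}

\title[Partition universality and density]{Partition universality for graphs and hypergraphs of bounded density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, up to a factor $n^{o(1)}$, how many edges a $k$-uniform hypergraph needs if every $r$-colouring of it is to have a colour class containing all $n$-vertex $k$-uniform hypergraphs of bounded degree and density at most $d$. The answer is $n^{k-1/d}$, the same as without colours. In particular, $k$-uniform hypergraphs of maximum degree $\Delta$ have size-Ramsey number at most $n^{k-k/\Delta+o(1)}$. For graphs the result extends to maximum degree $n^{o(1)}$. Beyond this, colours do have a price: for $D$-degenerate graphs of maximum degree $\Delta\le n^{1/3}$ the answer is $\Delta^{1/D}n^{2-1/D+o(1)}$.
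\end{abstract}

\maketitle

\section{Introduction}

Ramsey theory studies hosts so rich that no colouring of them can avoid a prescribed pattern. Erd\H{o}s, Faudree, Rousseau and Schelp~\cite{EFRS} proposed measuring such a host by its number of edges. For a $k$-uniform hypergraph $H$, or \emph{$k$-graph}, the \emph{size-Ramsey number} $\hat r_r(H)$ is the least number of edges in a $k$-graph all of whose $r$-edge-colourings contain a monochromatic copy of~$H$. Our concern is with sparse $H$ on a large number $n$ of vertices.

Consider first graphs of fixed maximum degree $\Delta$. Beck~\cite{Beck} showed that paths have linear size-Ramsey number, while R\"odl and Szemer\'edi~\cite{RS} found graphs with $\Delta=3$ that do not. Their lower bound was raised to $n\exp(c\sqrt{\log n})$ by Tikhomirov~\cite{Tikho}. The first upper bound with exponent less than two was $n^{2-1/\Delta+o(1)}$, due to Kohayakawa, R\"odl, Schacht and Szemer\'edi~\cite{KRSS}. For $\Delta=3$ this was improved in~\cite{CNT,DP}. Allen and B\"ottcher~\cite{AB} obtained $n^{2-1/(\Delta-1)+o(1)}$ for $\Delta\ge4$, and $n^{2-1/D+o(1)}$ for graphs that are also $D$-degenerate. Very recently Campos, Dahia, Marciano and Mota~\cite{CDMM} used containers to reach the exponent
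\begin{equation}\label{eq:CDMM}
 2-\frac{2(\Delta-1)}{\Delta^2+\Delta-4}\,.
\end{equation}

Less is known for hypergraphs, where the problem was introduced by Dudek, La Fleur, Mubayi and R\"odl~\cite{DLMR}. Allen, B\"ottcher and Mergoni Cecchelli~\cite{ABM} extended the degenerate case of~\cite{AB}, proving the bound $n^{k-1/D+o(1)}$ for $D$-degenerate $k$-graphs of bounded degree. For maximum degree $\Delta$ this saves about $1/\Delta$ in the exponent over the complete host, whatever the value of~$k$.

These upper bounds come from hosts that serve a whole class at once. A $k$-graph is \emph{universal} for a class $\cG$ if it contains every member of $\cG$. It is \emph{$r$-partition universal} for $\cG$ if in each $r$-colouring of its edges some colour class is universal for~$\cG$. Counting shows that a universal host for the $n$-vertex $k$-graphs of maximum degree $\Delta$ has $\Omega(n^{k-k/\Delta})$ edges~\cite{ACKRRS,HPP}. Without colours this exponent is correct, by work of Alon and Capalbo~\cite{AC} for graphs, and of Hetterich, Parczyk and Person~\cite{HPP} and Nenadov~\cite{Nen} for hypergraphs. It is natural to ask whether colouring makes the exponent larger. Binomial random hosts cannot attain the counting bound in general, because of small dense subgraphs. For instance, $G(N,p)$ needs $p=\Omega(N^{-2/(\Delta+2)})$ to be Ramsey for $K_{\Delta+1}$~\cite{RR}.

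We show that for bounded degree the exponent does not grow, in any uniformity. Following Alon, Dodson, Jackson, McCarty, Nenadov and Southern~\cite{ADJMNS}, who studied universality for graphs, we work with a parameter that covers both maximum degree and degeneracy. A $k$-graph has \emph{density at most $d$} if each of its subgraphs $H'$ satisfies $e(H')\le d\,v(H')$. We write $\cH^k(d,\Delta,n)$ for the class of $k$-graphs with at most $n$ vertices, density at most $d$ and maximum degree at most~$\Delta$.

\begin{theorem}\label{thm:main}
Let $k,r\ge2$ and $\Delta\ge1$ be integers, and let $d\ge\frac1{k-1}$ and $\mu>0$. For all sufficiently large $n$ there is a $k$-graph with at most $n^{k-1/d+\mu}$ edges that is $r$-partition universal for $\cH^k(d,\Delta,n)$.
\end{theorem}

A $D$-degenerate $k$-graph has density at most $D$, so Theorem~\ref{thm:main} contains the edge bounds of~\cite{AB,ABM}, though not their statements about binomial random hosts. A $k$-graph of maximum degree $\Delta$ has density at most $\Delta/k$, which gives the following.

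\begin{corollary}\label{cor:degree}
For fixed $k,r,\Delta\ge2$, the least number of edges in a $k$-graph that is $r$-partition universal for the $n$-vertex $k$-graphs of maximum degree at most $\Delta$ is $n^{k-k/\Delta+o(1)}$. In particular, each such $k$-graph $H$ has $\hat r_r(H)\le n^{k-k/\Delta+o(1)}$.
\end{corollary}

Thus the saving in the exponent for hypergraphs is multiplied by about $k$. For $k=2$ and $\Delta\ge3$ the corollary improves on~\eqref{eq:CDMM}.

Some restriction on degrees is needed in Theorem~\ref{thm:main} when $k\ge3$. The hedgehogs of Conlon, Fox and R\"odl~\cite{CFR} are $3$-graphs of density at most one whose four-colour Ramsey number is exponential in their maximum degree. For graphs, however, we can let the degree grow. Let $\cG(D,\Delta,n)$ be the class of $D$-degenerate graphs with at most $n$ vertices and maximum degree at most~$\Delta$.

\begin{theorem}\label{thm:graphs}
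Let $r,D\ge2$ be integers, let $d\ge1$ and $\mu>0$, and let $n$ be sufficiently large.
\begin{enumerate}
\item\label{graphs:dens} For every $\Delta\ge1$ there is a graph with at most $\Delta^2n^{2-1/d+\mu}$ edges that is $r$-partition universal for $\cH^2(d,\Delta,n)$.
\item\label{graphs:degen} For every $1\le\Delta\le n^{1/3}$ there is a graph with at most $\Delta^{1/D}n^{2-1/D+\mu}$ edges that is $r$-partition universal for $\cG(D,\Delta,n)$.
\end{enumerate}
\end{theorem}

Our last result shows that Theorem~\ref{thm:main}, Theorem~\ref{thm:graphs}\ref{graphs:dens} for $\Delta=n^{o(1)}$, and Theorem~\ref{thm:graphs}\ref{graphs:degen} all have the best possible exponent, once $\Delta$ exceeds a constant.

\begin{theorem}\label{thm:lower}
Given integers $k,D\ge2$ and $d\ge\frac1{k-1}$, there is $c>0$ such that the following hold for all sufficiently large $n$.
\begin{enumerate}
\item\label{lower:dens} If $\Delta\ge4kd$, then every universal $k$-graph for $\cH^k(d,\Delta,n)$ has at least $cn^{k-1/d}$ edges.
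\item\label{lower:degen} If $2D+1\le\Delta\le n^{1/3}$, then every $2$-partition universal graph for $\cG(D,\Delta,n)$ has at least $c(\Delta/\log n)^{1/D}n^{2-1/D}$ edges.
\end{enumerate}
\end{theorem}

Allen, B\"ottcher and Liebenau~\cite{ABL} constructed a graph with $n^{2-1/D+o(1)}$ edges that contains all $D$-degenerate graphs on $n$ vertices, regardless of their degrees. So when $\Delta$ is a small power of $n$, partition universality is polynomially more expensive than universality, and the factor between them is $\Delta^{1/D}n^{o(1)}$.

We do not settle the question of R\"odl and Szemer\'edi whether some graphs of bounded degree have size-Ramsey number at least $n^{1+c}$; see~\cite{Conlon}. Our lower bounds apply to universal hosts only. They do show that no universal host can improve the exponent in Corollary~\ref{cor:degree}.

\subsection*{Organisation}
Section~\ref{sec:prelim} collects notation and tools. In Section~\ref{sec:outline} we describe the proof and state three main lemmas, from which Theorems~\ref{thm:main} and~\ref{thm:graphs} are derived in Section~\ref{sec:mainproof}. The lemmas are proved in Sections~\ref{sec:blocks}, \ref{sec:host} and~\ref{sec:avoid}, and Theorem~\ref{thm:lower} in Section~\ref{sec:lower}.

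\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
Logarithms are natural. A graph is \emph{$K$-degenerate} if its vertices have an order in which each has at most $K$ earlier neighbours. The \emph{shadow} $\partial\cB$ of a set system $\cB$ is the graph on $\bigcup\cB$ in which two elements are adjacent when some member of $\cB$ contains both. The shadow of a hypergraph is the shadow of its edge set.

A \emph{$T$-partite $T$-graph} always comes with its parts labelled $1,\dots,T$, and each edge has one vertex in each part. We assume it has no isolated vertices, and identify it with its set of edges. An \emph{embedding} of one such hypergraph into another is an injection on vertices that preserves labels of parts and maps edges to edges. Note that an embedding is determined by the images of the edges.

Given $T$ and $N$, we fix disjoint sets $V_1,\dots,V_T$ of size $N$ and write $\Omega=V_1\times\dots\times V_T$ for the complete $T$-partite $T$-graph on them. For $f\in\Omega$ and $v\in V_j$, the edge $f[v]$ is obtained from $f$ by replacing its vertex in $V_j$ with $v$.

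\subsection{Probabilistic tools and containers}
We use the following forms of the Chernoff bound (see~\cite{JLR}). If $Z$ is binomial and $\lambda\ge\Exp Z$, then
\begin{equation}\label{eq:chernoff}
 \Prob(Z\ge2\lambda)\le e^{-\lambda/3}\qquad\text{and}\qquad\Prob(Z\le\Exp Z/2)\le e^{-\Exp Z/8}\,.
\end{equation}
We also need a consequence of the Lov\'asz Local Lemma.

\begin{lemma}\label{lem:LLL}
Let $(L_x)_{x\in W}$ be independent random variables. Consider finitely many events $\cE$, each determined by the variables indexed by a non-empty finite set $U(\cE)\subseteq W$. If
\[\sum_{\cE\,:\,x\in U(\cE)}2^{|U(\cE)|}\,\Prob(\cE)\le\tfrac12\qquad\text{for every }x\in W,\]
then with positive probability none of the events occurs.
\end{lemma}
\begin{proof}
Put $y_\cE=2^{|U(\cE)|}\Prob(\cE)$. For each $x$, the product of $1-y_{\cE'}$ over the events with $x\in U(\cE')$ is at least $\frac12$. Hence the product over the events with $U(\cE')\cap U(\cE)\ne\emptyset$ is at least $2^{-|U(\cE)|}$. Multiplying by $y_\cE$ gives at least $\Prob(\cE)$, which is the hypothesis of the general Local Lemma~\cite[Lemma~5.1.1]{AS}.
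\end{proof}

Our main external input is the container lemma of Campos and Cheng~\cite{CC}, which we quote in the form given in~\cite[Theorem~1.5]{CDMM}. A set is \emph{independent} in a hypergraph if it contains no edge.

\begin{theorem}[Campos and Cheng]\label{thm:containers}
Let $\cC$ be a hypergraph on $V$ whose edges have size at most $h$, and let $0<q<\beta<\frac12$. There are a family $\cS$ of subsets of $V$, each of size at most $2^8q\beta^{-1}|V|(\log|V|)(\log h)$, and a map $g\colon\cS\to2^V$ with the following property. For every independent set $I$ there is $S\in\cS$ such that $X=g(S)$ satisfies $S\subseteq I\subseteq X$, and there is a family $\cY$ of subsets of $V$ with
\[\sum_{A\in\cY}q^{|A|}\le\beta q|X|\]
such that every edge of $\cC$ inside $X$ contains a non-empty member of $\cY$.
\end{theorem}

\section{Proof strategy and main lemmas}\label{sec:outline}

Our host is a random union of cliques of constant size $T$. We choose about $N^s$ random edges of $\Omega$, where $N$ is slightly larger than $n$ and $s$ is slightly larger than $k-1/d$, and we put a complete $k$-graph on each. The use of random cliques for size-Ramsey problems goes back to Dragani\'c and Petrova~\cite{DP}.

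A small dense part of the target $H$ cannot be assembled from different cliques, but it can be placed inside one. We therefore cover the edges of $H$ by vertex sets of bounded size, called \emph{blocks}, and give each block its own clique. The expected number of ways to do this for a family $\cB$ of blocks is of order $N^{\pi_s(\cB)}$, where
\[\pi_s(\cB)=\Big|\bigcup\cB\Big|-\sum_{B\in\cB}\big(|B|-s\big)\,.\]
A single block has $\pi_s=s$. For the embedding to survive the deletion of most cliques, no subfamily should be rarer than a single block. The key point is that this can always be arranged: we merge any subfamily that is too rare, and the density of $H$ keeps the merged blocks bounded. Blocks may overlap, and no structural information about $H$ is needed beyond its density.

Next we pad every block to size $T$ with new vertices. Ramsey's theorem inside each clique then turns the colouring problem into a density problem for $T$-partite $T$-graphs. A similar padding was used for complete hosts by Conlon, Fox and Sudakov~\cite{CFS}.

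To solve the density problem we follow the plan of~\cite{CDMM}. We apply Theorem~\ref{thm:containers}, and show that a large container holds a copy of the target avoiding the family $\cY$. In~\cite{CDMM} this last step is done for graphs of bounded degree, by regularity and counting. We use dependent random choice and the Local Lemma instead, which allows any uniformity and growing degrees.

\subsection{Main lemmas and definitions}
Our first lemma supplies the blocks. Its proof is a closure argument of the kind used by Shelah and Spencer~\cite{SS}, and for finding roots in~\cite{AB}.

\begin{lemma}[blocks]\label{lem:blocks}
Let $k\ge2$, $d\ge\frac1{k-1}$ and $0<\delta<1/d$, and put $s=k-\delta$ and $b=k/(1-\delta d)$. Every $k$-graph $H$ of density at most $d$ and maximum degree at most $\Delta$ has a family $\cB$ of vertex sets of size at most $b$ with the following properties.
\begin{enumerate}
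\item\label{blocks:cover} Each edge of $H$ lies in a member of $\cB$, each vertex lies in at most $\Delta$ members, and $|\cB|\le e(H)$.
\item\label{blocks:pi} Every non-empty $\cB'\subseteq\cB$ has $\pi_s(\cB')\ge s$.
\item\label{blocks:shadow} The shadow $\partial\cB$ is $b\Delta$-degenerate. If $k=2$, it is also $(b^2/\delta)$-degenerate.
\end{enumerate}
\end{lemma}

\begin{definition}[padding]
Let $\cB$ be a set system and let $\phi\colon\bigcup\cB\to[T]$ be injective on each member of $\cB$. Put each $x\in\bigcup\cB$ in part $\phi(x)$. Extend each $B\in\cB$ to an edge by adding a new vertex, used for no other block, in each part $j\notin\phi(B)$. The resulting $T$-partite $T$-graph is a \emph{$T$-padding} of $\cB$.
\end{definition}

The following definition describes the hypergraphs we can embed. It compares the number of copies of $A$ through a vertex with the expected number of copies of $A$ per edge in a random subset of $\Omega$ of density $q$.

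\begin{definition}[thin]
A $T$-partite $T$-graph $J$ is \emph{$(N,q)$-thin} if, for every vertex $x$ of $J$ and every $T$-partite $T$-graph $A$ with $e(A)\ge2$, at most
\[N^{v(A)-T}q^{e(A)-1}\]
embeddings of $A$ into $J$ have $x$ in their image. It is \emph{$(N,q,K,\eta)$-admissible} if in addition $v(J)\le N^{1-\eta}$ and $\partial J$ is $K$-degenerate.
\end{definition}

\begin{lemma}[sparse hosts]\label{lem:host}
Given $T\ge2$, $K\ge1$ and $0<\gamma,\eta<1$, the following holds for all sufficiently large $N$. If $N^{1-T}\le q\le N^{-\eta}$, then there is $\Gamma\subseteq\Omega$ with $|\Gamma|\le2qN^{T+\eta}$ such that every $(N,q,K,\eta)$-admissible $T$-partite $T$-graph embeds into every $\Gamma'\subseteq\Gamma$ with $|\Gamma'|\ge\gamma|\Gamma|$.
\end{lemma}

We deduce Lemma~\ref{lem:host} from Theorem~\ref{thm:containers} and the next lemma, which concerns dense hypergraphs only.

\begin{lemma}[avoiding a cover]\label{lem:avoid}
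Given $T\ge2$, $K\ge1$ and $0<\gamma,\eta<1$, the following holds for all sufficiently large $N$. Let $q>0$ and $\tilde q=qN^{\eta/2}$. Suppose that $X\subseteq\Omega$ has $|X|\ge\gamma N^T$, and that $\cY$ is a family of subsets of $\Omega$, each of size at least two, with $\sum_{A\in\cY}\tilde q^{\,|A|}\le\tilde qN^T$. Then every $(N,q,K,\eta)$-admissible $T$-partite $T$-graph has a copy in $X$ that contains no member of $\cY$.
\end{lemma}

\section{Proof of the main theorems}\label{sec:mainproof}

We first translate Lemma~\ref{lem:host} into a statement about colourings.

\begin{lemma}\label{lem:colour}
Given integers $k,r\ge2$ and $K_0\ge1$, there is $T\ge k+4$ such that the following holds for each $0<\eta<1$ and all sufficiently large $N$. If $N^{1-T}\le q\le N^{-\eta}$, then some $k$-graph $G$ with at most $2^{T+1}qN^{T+\eta}$ edges is $r$-partition universal for the class of $k$-graphs $H$ on at most $N$ vertices that have a family $\cB$ of vertex sets such that
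\begin{enumerate}
\item each edge of $H$ lies in a member of $\cB$,
\item $\partial\cB$ is $K_0$-degenerate, and
\item every $T$-padding of $\cB$ is $(N,q)$-thin and has at most $N^{1-\eta}$ vertices.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\ell=\max(K_0+1,k)$. By Ramsey's theorem we can choose $T\ge k+4$ such that every $r$-colouring of the $k$-subsets of $[T]$ has a monochromatic $\ell$-set. Let $\Gamma$ be given by Lemma~\ref{lem:host} with $K=\max(K_0,T)$ and $\gamma^{-1}=r\binom T\ell$. Let $G$ be the $k$-graph on $V_1\cup\dots\cup V_T$ whose edges are all $k$-subsets of edges of $\Gamma$. Then $e(G)\le2^T|\Gamma|$, as required.

Fix an $r$-colouring of $G$. For each $f\in\Gamma$ there are a colour $\chi$ and an $\ell$-set $P\subseteq[T]$ such that all $k$-subsets of $f\cap\bigcup_{j\in P}V_j$ have colour $\chi$. The same pair $(\chi,P)$ occurs for all $f$ in some $\Gamma'\subseteq\Gamma$ with $|\Gamma'|\ge\gamma|\Gamma|$.

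Now let $H$ and $\cB$ be as in the statement. As $\ell>K_0$, the graph $\partial\cB$ has a proper colouring $\phi$ with colours from $P$. Let $J$ be the corresponding padding. Listing the new vertices last shows that $\partial J$ is $K$-degenerate, so $J$ is admissible and embeds into $\Gamma'$. Each edge of $H$ lies in a block, so it is mapped into $f\cap\bigcup_{j\in P}V_j$ for some $f\in\Gamma'$, and its image has colour $\chi$. Vertices of $H$ in no block are isolated, and we map them to unused vertices. Since $\chi$ does not depend on $H$, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Theorem~\ref{thm:graphs}\ref{graphs:dens}]
In both cases we find a host with at most $\Delta^2n^{k-1/d+\mu}$ edges. For Theorem~\ref{thm:main}, where $\Delta$ is fixed, it then suffices to replace $\mu$ with $\mu/2$. We may assume $\Delta\le n$.

Choose $\delta>0$ with $1/d-\mu/2<\delta<1/d$, and let $s$ and $b$ be as in Lemma~\ref{lem:blocks}. Note that $1<s<k$. Put $K_0=\lceil b^2/\delta\rceil$ if $k=2$, and $K_0=\lceil b\Delta\rceil$ otherwise. Let $T$ be given by Lemma~\ref{lem:colour}, and choose $0<\eta<\frac14$ with $(1+2\eta)(s+\eta)<s+\mu/2$. When $k=2$, none of these constants depends on $\Delta$. Set
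\[N=\lceil n^{1+2\eta}\rceil\qquad\text{and}\qquad q=2\Delta^2N^{s-T}\,.\]
Since $s>1$ and $T\ge k+4$, we have $N^{1-T}\le q\le N^{-\eta}$. For large $n$, the host from Lemma~\ref{lem:colour} has at most
\[2^{T+2}\Delta^2N^{s+\eta}\le\Delta^2n^{s+\mu/2}\le\Delta^2n^{k-1/d+\mu}\]
edges.

Given $H\in\cH^k(d,\Delta,n)$, take $\cB$ from Lemma~\ref{lem:blocks} and let $J$ be any $T$-padding of $\cB$. Then $J$ has maximum degree at most $\Delta$, at most $dn\le N$ edges, and at most $n+Tdn\le N^{1-\eta}$ vertices. It remains to check that $J$ is $(N,q)$-thin.

Let $A$ be a $T$-partite $T$-graph with $e\ge2$ edges and $\kappa$ components. We may assume that $A$ embeds into $J$. The edges of $J$ that come from a non-empty $\cB'\subseteq\cB$ cover
\[\Big|\bigcup\cB'\Big|+\sum_{B\in\cB'}\big(T-|B|\big)=\pi_s(\cB')+(T-s)|\cB'|\ge s+(T-s)|\cB'|\]
vertices. Applying this to the image of each component of $A$ gives $v(A)\ge\kappa s+(T-s)e$, and therefore
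\begin{equation}\label{eq:thinlower}
 N^{v(A)-T}q^{e-1}\ge N^{(\kappa-1)s}(2\Delta^2)^{e-1}\,.
\end{equation}
To specify an embedding of $A$ whose image contains a given vertex $x$, first choose an edge of $A$ whose image contains $x$, and then that image. There are at most $e\Delta$ ways to do so. Next choose the image of one edge from each other component, in at most $N$ ways each. The remaining edges can be ordered so that each meets an earlier edge, and then each has at most $\Delta$ possible images. The total is at most $e\Delta^{e-\kappa+1}N^{\kappa-1}$. As $e\le2^{e-1}$, $e\le2(e-1)$ and $s>1$, this is at most the right-hand side of~\eqref{eq:thinlower}.
\end{proof}

For degenerate graphs the edges themselves serve as blocks, but we must count more carefully to obtain the correct power of $\Delta$.

\begin{proof}[Proof of Theorem~\ref{thm:graphs}\ref{graphs:degen}]
Let $T$ be given by Lemma~\ref{lem:colour} for $k=2$ and $K_0=D$. Choose $0<\eta<\frac14$ with $(1+2\eta)(2-1/D+\eta)<2-1/D+\mu$, and set
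\[N=\lceil n^{1+2\eta}\rceil,\qquad q_0=(\Delta/N)^{1/D},\qquad C=16DT^4,\qquad q=CN^{2-T}q_0\,.\]
For large $n$ we have $N^{1-T}\le q\le N^{-\eta}$, and the host from Lemma~\ref{lem:colour} has at most $\Delta^{1/D}n^{2-1/D+\mu}$ edges. Since $D\ge2$ and $N\ge\Delta^3$, we also have
\begin{equation}\label{eq:Nq}
 Nq_0\ge(N\Delta)^{1/2}\ge\Delta^2\,.
\end{equation}
Fix $H\in\cG(D,\Delta,n)$ together with a $D$-degenerate order of its vertices.

\begin{claim}\label{cl:count}
Let $F$ be a graph with $v$ vertices, none of them isolated, and $e\ge2$ edges. For each $x\in V(H)$, at most $Dv^2N^{v-2}q_0^{e-1}$ embeddings of $F$ into $H$ have $x$ in their image.
\end{claim}
\begin{proof}
We may assume that $F$ is $D$-degenerate. A component with $v_i$ vertices and $e_i$ edges then has $e_i-1\le D(v_i-2)$, and so
\begin{equation}\label{eq:comp}
 N^{v_i-2}q_0^{e_i-1}\ge\Delta^{v_i-2}\,.
\end{equation}
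There are $v$ choices for the vertex $w$ that is mapped to $x$. We fix $w$ and separate three cases.

Suppose that $F$ has $\kappa\ge2$ components. The component of $w$ has at most $\Delta\cdot\Delta^{v_i-2}$ embeddings. Each other component has at most $2e(H)\Delta^{v_i-2}\le N\Delta^{v_i-2}$, as we may start by placing one of its edges. By~\eqref{eq:Nq} and~\eqref{eq:comp}, the product of these bounds is at most
\[\Delta N^{\kappa-1}\prod_i\Delta^{v_i-2}\le(N^2q_0)^{\kappa-1}\prod_iN^{v_i-2}q_0^{e_i-1}=N^{v-2}q_0^{e-1}\,.\]

Suppose next that $F$ is a tree, so that $v=e+1\ge3$. By~\eqref{eq:Nq}, the number of embeddings is at most $\Delta^{v-1}\le\Delta^{2(v-2)}\le(Nq_0)^{v-2}=N^{v-2}q_0^{e-1}$.

Finally, suppose that $F$ is connected and contains a cycle $Q$. There are at most $v$ choices for the vertex $z$ of $Q$ whose image comes last in the order of $H$. Take a shortest path from $w$ to $Q$, and continue it through all vertices of $Q$, going round in a direction for which the path does not end at $z$. Extend this path to a spanning tree rooted at $w$, and embed $F$ along the tree. The successor of $z$ on the path is mapped to an earlier neighbour of the image of $z$, so it has at most $D$ possible images. Every other vertex apart from $w$ has at most $\Delta$. This gives at most $vD\Delta^{v-2}$ embeddings, and~\eqref{eq:comp} finishes the proof of the claim.
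\end{proof}

Let $J$ be a $T$-padding of $E(H)$. It has at most $n+TDn\le N^{1-\eta}$ vertices. Let $A$ be a $T$-partite $T$-graph with $e\ge2$ edges. An embedding of $A$ into $J$ sends exactly two vertices of each edge to $V(H)$, and there are at most $T^{2e}$ possibilities for these pairs. The pairs form a graph $F$ with $e$ edges and $v=v(A)-(T-2)e\le2e$ vertices. The embedding of $A$ is determined by the resulting embedding of $F$ into $H$. If the image of $A$ contains a given new vertex of $J$, then the image of $F$ contains both ends of the corresponding edge of $H$. So by Claim~\ref{cl:count}, the number of embeddings of $A$ through any given vertex of $J$ is at most
\[T^{2e}\cdot4De^2N^{v-2}q_0^{e-1}\le C^{e-1}N^{v-2}q_0^{e-1}=N^{v(A)-T}q^{e-1}\,.\]
Thus $J$ is $(N,q)$-thin, and Lemma~\ref{lem:colour} applies with $\cB=E(H)$.
\end{proof}

\section{Merging edges into blocks: The proof of Lemma~\ref{lem:blocks}}\label{sec:blocks}

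\begin{proof}[Proof of Lemma~\ref{lem:blocks}]
We maintain a partition of $E(H)$ into non-empty classes $E_i$ whose vertex sets $B_i=\bigcup E_i$ satisfy
\begin{equation}\label{eq:invariant}
 |B_i|-s\le\delta|E_i|\,.
\end{equation}
At the start every edge is its own class, and~\eqref{eq:invariant} holds with equality. Suppose that some non-empty set $I$ of indices has
\[\Big|\bigcup_{i\in I}B_i\Big|-\sum_{i\in I}\big(|B_i|-s\big)<s\,.\]
Then $|I|\ge2$, and we merge the classes indexed by $I$. The new class satisfies~\eqref{eq:invariant}, because
\[\Big|\bigcup_{i\in I}B_i\Big|-s<\sum_{i\in I}\big(|B_i|-s\big)\le\delta\sum_{i\in I}|E_i|\,.\]
Each step lowers the number of classes, so the process stops. Let $\cB$ consist of the final sets $B_i$. Then~\ref{blocks:pi} holds by the stopping rule. Property~\ref{blocks:cover} holds because the classes partition $E(H)$ and each vertex of $B_i$ lies in an edge of $E_i$. The density of $H$ gives $|E_i|\le d|B_i|$, so~\eqref{eq:invariant} yields $(1-\delta d)|B_i|\le s$, and hence $|B_i|\le b$.

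The graph $\partial\cB$ has maximum degree at most $b\Delta$, which gives the first part of~\ref{blocks:shadow}. For the second part let $k=2$, let $U\subseteq V(H)$, and let $\cB'$ consist of the blocks with at least two vertices in $U$. If $\cB'$ is non-empty, then
\[0\le\pi_s(\cB')\le|U|+\sum_{B\in\cB'}|B\setminus U|-\sum_{B\in\cB'}\big(|B|-s\big)=|U|-\sum_{B\in\cB'}\big(|B\cap U|-s\big)\le|U|-\delta|\cB'|\,.\]
So $U$ spans at most $b^2|U|/(2\delta)$ edges of $\partial\cB$. Every subgraph of $\partial\cB$ therefore has a vertex of degree at most $b^2/\delta$.
\end{proof}

\section{Sparse hosts from containers: The proof of Lemma~\ref{lem:host}}\label{sec:host}

\begin{proof}[Proof of Lemma~\ref{lem:host}]
Put $p=qN^\eta\le1$ and $\tilde q=qN^{\eta/2}$. For large $N$ we have $\tilde q<\frac14$, and also $\tilde qN^T\ge N$.

Fix an admissible $J$ with at least one edge. Let $\cC$ be the hypergraph on the vertex set $\Omega$ whose edges are the copies of $J$. Apply Theorem~\ref{thm:containers} to $\cC$ with $\tilde q$ in place of $q$, with $\beta=\frac14$ and with $h=N^T$. We call the sets $X$ that the theorem assigns to independent sets \emph{containers}. Each member of $\cS$ has size at most $2^{10}\tilde qN^T(T\log N)^2$, so there are at most $\exp(\tilde qN^T\log^4N)$ containers. Every subset of $\Omega$ with no copy of $J$ lies in one of them.

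We claim that every container $X$ has $|X|\le\gamma N^T/4$. Suppose not, and let $\cY$ be the family given for $X$. Since $\sum_{A\in\cY}\tilde q^{\,|A|}\le\tilde q|X|/4$, at most $|X|/4$ members of $\cY$ are singletons. Deleting their elements from $X$ leaves a set $X^*$ with $|X^*|\ge\gamma N^T/8$. Apply Lemma~\ref{lem:avoid}, with $\gamma/8$ in place of $\gamma$, to $X^*$ and the members of $\cY$ of size at least two. It gives a copy of $J$ in $X$ that contains no non-empty member of $\cY$, a contradiction.

To describe an admissible $J$ up to isomorphism, list its vertices in a $K$-degenerate order of $\partial J$. For each vertex, record its part, its earlier neighbours, and which sets of these form an edge with it. This shows that there are at most $N\big(T(N+1)^K2^{2^K}\big)^N\le\exp(N\log^2N)$ choices of $J$. Over all $J$ we therefore have at most $\exp(2\tilde qN^T\log^4N)$ containers.

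Let $\Gamma$ contain each element of $\Omega$ independently with probability $p$. By~\eqref{eq:chernoff}, a given container $X$ has $|\Gamma\cap X|\ge\gamma pN^T/2$ with probability at most $\exp(-\gamma pN^T/12)$. Since $p=N^{\eta/2}\tilde q$, with probability $1-o(1)$ this happens for no container. Also $pN^T/2\le|\Gamma|\le2pN^T$ with probability $1-o(1)$. Fix $\Gamma$ with both properties. If $\Gamma'\subseteq\Gamma$ has no copy of some admissible $J$, then $\Gamma'$ lies in a container, and so $|\Gamma'|<\gamma pN^T/2\le\gamma|\Gamma|$.
\end{proof}

\section{Embeddings that avoid a cover: The proof of Lemma~\ref{lem:avoid}}\label{sec:avoid}

We first pass to a subgraph of $X$ in which a greedy embedding always has many choices. We then give each vertex of $J$ a short random list of permitted images. The lists are long enough to meet every set of choices, and short enough that no member of $\cY$ can be formed from them.

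The first step is the simultaneous form of dependent random choice due to Fox, Sankar, Simkin, Tidor and Zhou~\cite{FSSTZ}. We include a proof of the version we need. For $X'\subseteq\Omega$, $j\in[T]$ and $f_1,\dots,f_L\in X'$, we call
\[\big\{v\in V_j: f_i[v]\in X'\text{ for all }i\in[L]\big\}\]
an \emph{$L$-extension set} of $X'$.

\begin{lemma}\label{lem:drc}
Given $T,L\ge1$ and $0<\gamma,\zeta<1$, the following holds for all sufficiently large $N$. Every $X\subseteq\Omega$ with $|X|\ge\gamma N^T$ has a non-empty subset $X'$ all of whose $L$-extension sets have size at least $N^{1-\zeta}$.
\end{lemma}
\begin{proof}
Let $t=\lceil(TL+1)/\zeta\rceil$. For each $j\in[T]$, let $S_j$ consist of $t$ independent uniform samples from $V_j$. For $Z\subseteq\Omega$ put
\[\Pi_jZ=\{f\in Z:f[v]\in Z\text{ for all }v\in S_j\}\,.\]
The operators $\Pi_j$ commute, and we set $X'=\Pi_1\cdots\Pi_TX$. If $Z$ is a fixed set of density $z$ in $\Omega$, then by convexity $\Pi_jZ$ has expected density at least $z^{t+1}$. Applying this $T$ times, with Jensen's inequality, shows that $X'$ has expected density at least $\gamma^{(t+1)^T}$. So $X'$ is non-empty with at least this probability.

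Fix $j$, and let $Z$ be obtained from $X$ by applying all $\Pi_i$ with $i\ne j$. Then $Z$ is independent of $S_j$, and $X'=\Pi_jZ$. For $f_1,\dots,f_L\in\Omega$, let $W$ be the set of $v\in V_j$ with $f_i[v]\in Z$ for all $i$. If all the $f_i$ lie in $X'$, then $S_j\subseteq W$, and consequently $f_i[v]\in X'$ for all $v\in W$ and all $i$. Hence $X'$ can have an $L$-extension set in $V_j$ of size less than $N^{1-\zeta}$ only if one of the at most $N^{TL}$ sets $W$ has size less than $N^{1-\zeta}$ and contains $S_j$. Given $Z$, this has probability at most $N^{TL-\zeta t}\le1/N$. For large $N$ we have $T/N<\gamma^{(t+1)^T}$, so some outcome has the required properties.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:avoid}]
Let $J$ be admissible. Put $L=2^K$, $\zeta=\eta/(32T)$ and $m=\lceil N^{2\zeta}\rceil$, and let $X'\subseteq X$ be given by Lemma~\ref{lem:drc}. For each vertex $x$ of $J$, say in part $j$, let $L_x$ consist of $m$ independent uniform samples from $V_j$. We define three kinds of bad events, and bound the contribution of each kind to the sum in Lemma~\ref{lem:LLL} at a fixed vertex.

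First, for each $x$ in part $j$, it is bad if $L_x$ misses some $L$-extension set of $X'$ in $V_j$. The contribution is at most $2N^{TL}\exp(-mN^{-\zeta})=o(1)$.

Second, for distinct $x$ and $y$ in the same part, it is bad if $L_x$ meets $L_y$. The contribution is at most $4v(J)m^2/N\le4m^2N^{-\eta}=o(1)$.

Third, regard each $A\in\cY$ as a $T$-partite $T$-graph. For each embedding $\alpha$ of $A$ into $J$, it is bad if $u\in L_{\alpha(u)}$ for all $u\in V(A)$. This event depends on $v(A)$ lists and has probability at most $(m/N)^{v(A)}$. Since $J$ is $(N,q)$-thin and $v(A)\le T|A|$, the contribution is at most
\[\sum_{A\in\cY}\Big(\frac{2m}N\Big)^{v(A)}N^{v(A)-T}q^{|A|-1}\le\sum_{A\in\cY}(2m)^{T|A|}N^{-\eta(|A|-1)/2}\cdot\frac{\tilde q^{\,|A|}}{\tilde qN^T}\,.\]
For large $N$ we have $(2m)^T\le N^{\eta/8}$. As $|A|\ge2$, we also have $|A|-1\ge|A|/2$. So the first two factors in each summand have product at most $N^{-\eta|A|/8}\le N^{-\eta/4}$, and by our assumption on $\cY$ the whole sum is at most $N^{-\eta/4}$.

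By Lemma~\ref{lem:LLL} we can fix lists for which no bad event occurs. We now define a map $\psi$ with $\psi(x)\in L_x$, taking the vertices of $J$ in a $K$-degenerate order of $\partial J$. We maintain that, for every edge of $J$, the images of its vertices embedded so far lie in a common edge of $X'$. This holds at the start because $X'$ is non-empty.

Suppose that $x$, in part $j$, is the next vertex. The edges through $x$ meet the set of earlier vertices in at most $2^K=L$ different sets, none of which has a vertex in part $j$. For each of these sets, choose an edge of $X'$ containing its image. The chosen edges, repeated if necessary, define an $L$-extension set in $V_j$. This set meets $L_x$, and any choice of $\psi(x)$ in the intersection preserves our condition.

At the end $\psi$ maps every edge of $J$ to an edge of $X'$, and it is injective because the lists are disjoint. If the copy $\psi(J)$ contained some $A\in\cY$, then the restriction of $\psi^{-1}$ to $V(A)$ would be an embedding $\alpha$ for which a bad event of the third kind occurs. So $\psi(J)$ is the required copy.
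\end{proof}

\section{Lower bounds: The proof of Theorem~\ref{thm:lower}}\label{sec:lower}

Part~\ref{lower:dens} is a variant of the counting arguments in~\cite{ACKRRS,ADJMNS}.

\begin{proof}[Proof of Theorem~\ref{thm:lower}\ref{lower:dens}]
We may assume $\Delta=\lceil4kd\rceil$. Put $m=\lceil dn\rceil-1$. For $i\in[n]$ let $I_i$ be the real interval $[(i-1)d,id)$, and for $j\in[m]$ let
\[S_j=\{i\in[n]:I_i\cap[j-1,j]\ne\emptyset\}\,.\]
Then $|S_j|-1$ is the number of multiples of $d$ in $(j-1,j]$. Hence $|S_j|\le k$ and $\sum_j|S_j|\le m+n$. Consecutive sets $S_j$ intersect, no two of the sets share two elements, and each $i$ lies in at most $d+2\le\Delta$ of them. Their union $U$ has at least $n-k$ elements.

Extend the sets $S_j$, one element of $U$ at a time, to distinct $k$-sets $f_j$, never putting an element in more than $\Delta$ sets. At each step at most $km/\Delta\le n/4$ elements are excluded by the degree condition, and at most $k+\Delta$ for other reasons. So there are at least $n/2$ choices at each of at least $(k-1)m-n$ steps. We obtain at least $(n/2)^{(k-1)m-n}/(k!)^m$ different sequences $(f_1,\dots,f_m)$. Each of them is the edge set of a member of $\cH^k(d,\Delta,n)$. Indeed, if a vertex set $W$ contains $e$ of the $f_j$, then the intervals $I_i$ with $i\in W$ cover $e$ of the intervals $[j-1,j]$, and so $e\le d|W|$.

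Suppose that $G$ has $M$ edges and contains all these $k$-graphs. We can recover a sequence from an embedding of it as follows. Specify the image, which is a set of $m$ edges of $G$ with maximum degree at most $\Delta$. Specify the image of $f_1$, in at most $m$ ways, and then the image of each later $f_j$, in at most $k\Delta$ ways since it meets the image of $f_{j-1}$. Finally specify where each $S_j$ goes inside the image of $f_j$, in at most $k!$ ways. This determines the embedding on $U$, and hence every $f_j$. Therefore
\[(n/2)^{(k-1)m-n}\le\binom Mm\,m\,(k\Delta)^m(k!)^{2m}\,.\]
Taking $m$th roots and using $n/m=1/d+O(1/n)$ gives $M=\Omega(n^{k-1/d})$.
\end{proof}

In part~\ref{lower:degen}, the second colour lets us delete the vertices of large degree, as in~\cite{RS}. We then show that a graph of small maximum degree cannot accommodate many twins over a random hypergraph.

\begin{proof}[Proof of Theorem~\ref{thm:lower}\ref{lower:degen}]
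Let $G$ be $2$-partition universal for $\cG(D,\Delta,n)$, and put $L=\lceil4\log n\rceil$. Every universal graph for $\cG(D,2D+1,n)$ has at least $\frac1{100}n^{2-1/D}$ edges when $n$ is large (see~\cite{ABL}, as stated in~\cite[Theorem~4]{AB}). This gives the result if $\Delta<2DL$, so suppose $\Delta\ge2DL$. We may also assume that $e(G)\le n^2$ and, after discarding surplus isolated vertices, that $v(G)\le n^3$.

Let $R=8e(G)/n$. At most $n/4$ vertices have degree greater than $R$. Colour the edges at these vertices blue and all other edges red. There is no blue matching with $\lfloor n/2\rfloor$ edges, so the red graph $G'$ is universal for $\cG(D,\Delta,n)$. Its maximum degree is at most $R$.

Set
\[a=\lfloor n/\Delta\rfloor,\qquad m=La,\qquad t=\Big\lfloor\frac\Delta{2DL}\Big\rfloor,\qquad\tau=\frac{4R}{Lt}\,.\]
Let $f_1,\dots,f_m$ be independent uniformly random $D$-subsets of $[a]$. Form a graph $H$ from the independent set $[a]$ by adding, for each $i\in[m]$, a set of $t$ new vertices with neighbourhood $f_i$. Then $H$ is $D$-degenerate and has $a+mt\le n$ vertices. By~\eqref{eq:chernoff}, with probability $1-o(1)$ no element of $[a]$ lies in more than $2DL$ of the $f_i$. In that case $H\in\cG(D,\Delta,n)$, and so $H$ embeds into $G'$.

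Fix an injection $\psi\colon[a]\to V(G')$. Call a vertex of $G'$ \emph{light} if it has at most $\tau$ neighbours in $\psi([a])$. The numbers of such neighbours sum to at most $aR=mt\tau/4$, so at most $mt/4$ vertices are not light. Let $\cD_\psi$ consist of the $D$-subsets of $[a]$ whose image has at least $t/2$ light common neighbours. Double counting gives $|\cD_\psi|\cdot t/2\le aR\tau^{D-1}$, and hence $|\cD_\psi|\le m\tau^D$.

If $\psi$ extends to an embedding of $H$, then each index $i$ with $f_i\notin\cD_\psi$ uses more than $t/2$ vertices that are not light. So at least $m/2$ of the $f_i$ lie in $\cD_\psi$. Suppose that $m\tau^D\le\binom aD/(4e^2)$. Then this event has probability at most $2^m(4e^2)^{-m/2}=e^{-m}$. There are at most $n^{3a}$ choices of $\psi$, so $H$ embeds into $G'$ with probability at most $n^{3a}e^{-La}\le n^{-a}$, a contradiction.

It follows that $\tau=\Omega\big(a^{1-1/D}L^{-1/D}\big)$. Since $Lt\ge\Delta/(4D)$, we conclude that
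\[e(G)=\frac{nR}8=\frac{nLt\tau}{32}=\Omega\big(n\Delta\,a^{1-1/D}L^{-1/D}\big)=\Omega\big((\Delta/\log n)^{1/D}n^{2-1/D}\big)\,.\qedhere\]
\end{proof}

\end{document}
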